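\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\widehat{\Sigma}}

\begin{document}

\title{Fully marked surfaces are leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gabai and Yazdi proved that if the Euler class of a taut foliation of a closed hyperbolic 3-manifold evaluates to $\chi(S)$ on an incompressible surface $S$, then some surface homologous to $S$ is a union of leaves of a taut foliation with homotopic plane field. They conjectured that $S$ itself need not be. We disprove this conjecture, and we also remove hyperbolicity. In any closed oriented 3-manifold, $S$ itself is a union of leaves of such a foliation, under the necessary condition that no union of its torus components is null-homologous. A version holds for manifolds with toral boundary.
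\end{abstract}

\maketitle

\section{Introduction}

Thurston \cite{Th} showed that the Euler class of a taut foliation $\F$ of a closed 3-manifold satisfies
\[ \langle e(\F),[S]\rangle\geq\chi(S) \]
for every closed oriented surface $S$ without sphere components, with equality when $S$ is a union of leaves. An incompressible surface is \emph{algebraically fully marked} if equality holds for one of its two orientations. This property depends only on the homotopy class of the plane field $T\F$. So the strongest possible converse would say that such a surface is a union of leaves of some taut foliation in that homotopy class.

The fully marked surface theorem of Gabai and Yazdi \cite[Theorem 1.1]{GY} is a partial converse. It assumes that the manifold is closed and hyperbolic, and it realizes some surface $S'$ \emph{homologous} to $S$ as a union of leaves. It is an essential ingredient in Yazdi's counterexamples to the Euler class one conjecture \cite{Y1}. The surface $S'$ is obtained by moving $S$ across certain \emph{bad solid tori}, and Gabai and Yazdi conjectured that a change of surface is sometimes unavoidable \cite[Conjecture 1.5]{GY}. The theorem has the same form in the recent survey \cite{Y2}, and we know of no later improvement.

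Our main result is the full converse. Throughout, 3-manifolds are connected and oriented, and foliations are co-oriented. Surfaces are nonempty, embedded and co-oriented, and incompressible surfaces have no sphere components. When we say that $S$ is a union of leaves, we require the co-orientations to agree. The foliations in this introduction are $C^{\infty,0}$, as in \cite{GY}.

\begin{thm}\label{main}
Let $\F$ be a taut foliation of a closed 3-manifold $M$, and let $S\subset M$ be a closed incompressible surface. There is a taut foliation $\G$ which has $S$ as a union of leaves, and whose oriented plane field is homotopic to that of $\F$, if and only if
\begin{enumerate}
\item $\langle e(\F),[S]\rangle=\chi(S)$, and
\item no nonempty union of components of $S$ is null-homologous.
\end{enumerate}
\end{thm}

Given (1), Thurston's inequality is an equality on each component, so a null-homologous union of components consists of tori. Hence (2) is automatic when $M$ is atoroidal.

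\begin{cor}\label{hyp}
Let $\F$ be a taut foliation of a closed hyperbolic 3-manifold. Every algebraically fully marked surface, suitably oriented, is a union of leaves of a taut foliation with plane field homotopic to $T\F$. In particular, Conjecture 1.5 of \cite{GY} is false.
\end{cor}

At the other extreme, (1) is automatic for a torus.

\begin{cor}
A nonseparating incompressible torus in a closed 3-manifold, with either co-orientation, is a leaf of a taut foliation in every homotopy class of plane fields that contains a taut foliation.
\end{cor}

Gabai \cite{G83} proved that a norm-minimizing incompressible surface $S$ satisfying (2), in a closed irreducible 3-manifold, is a union of leaves of some taut foliation. Let $\mathcal P(S)$ be the set of homotopy classes of plane fields of all such foliations. By Theorem \ref{main}, it consists of the classes of all the taut foliations with $\langle e(\F),[S]\rangle=-x([S])$, where $x$ is the Thurston norm. Since $\langle e(\F),\cdot\rangle\ge -x$, equality at one point of an open face of the unit ball gives equality on the whole face.

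\begin{cor}
If two such surfaces $S$ and $S'$ are homologous, or if their classes lie in the cone over the same open face of the Thurston norm ball, then $\mathcal P(S)=\mathcal P(S')$.
\end{cor}

We now describe the proof. Put $S$ in general position. Away from the closed leaves of $\F|S$, it is easy to spin $\F$ onto $S$. The closed leaves, and the annuli in leaves of $\F$ that join them, lie in a circle bundle $K\subset M$ over a surface $\Sigma$. There $S$ is the preimage of a 1-manifold $s$. The foliation is described by a train track $\tau\subset\Sigma$ with a sign on each complementary region, which records how the leaves wind around the fibers.

The obvious way to make $S$ a leaf is to add $s$ to $\tau$. This can create disk regions with smooth boundary, and hence Reeb components; these come from the bad solid tori. Rather than move $s$, we discard $\tau$ and draw a new track containing $s$. Each quadrilateral region of the new track can be given either sign. The homotopy class of the plane field over a component of $\Sigma$ is measured by one number, and the tautness of $\F$ forces this number into the range covered by the choices of sign. The resulting foliation has no separating torus leaf. We then make it taut by reversing some of its torus leaves.

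Several ingredients come from earlier work. We follow \cite{GY} in controlling the plane field by a transverse flow. Matching holonomies by $I$-bundle replacement and self-similar homeomorphisms goes back to Gabai \cite{G92}; compare \cite[Operation 7.15]{GY}. The foliation over a quadrilateral is Gabai's stack of chairs \cite{G83}, and the effect of the stacking direction on the Euler class is used by Yazdi \cite{Y1} and Cigna \cite{Ci}. Xie \cite{X} constructs taut foliations of graph manifolds from vertical laminations whose regions are quadrilaterals and holed bigons, as ours essentially are. The relation between tautness and the direction of spiralling at a torus leaf is studied by Caillat-Gibert \cite{CG}.

\subsection{Outline}
Section 2 collects background. Section 3 introduces foliations with holonomy defects along finitely many circles, and shows how to remove the defects. Section 4 treats train tracks in the base of a circle bundle. Section 5 constructs $K$ and $\tau$, and proves the key inequality. Section 6 builds the new foliation. Section 7 makes it taut and completes the proof of Theorem \ref{main}. Section 8 treats toral boundary and records what remains open.

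\section{Background}

\subsection{Tautness and compact leaves}
A foliation is \emph{taut} if every leaf meets a closed transversal. In that case no closed leaf separates. Conversely, by Novikov \cite{N} and Goodman \cite{Go}, a non-taut foliation of a closed 3-manifold without sphere leaves has a \emph{dead end}. This is a compact submanifold whose boundary is a nonempty union of torus leaves, all co-oriented inward. Sphere leaves will not occur, by Reeb stability, since $M$ contains an incompressible surface.

\begin{thm}[Haefliger \cite{H}]\label{haef}
For a codimension-one foliation of a manifold with finitely generated first homology, the union of those leaves that are closed subsets is a closed subset.
\end{thm}

A \emph{packet} is a compact leaf $L$, or an embedded $L\times I$ that is foliated transversely to $I$ and has $L\times\partial I$ as leaves. A compact leaf that comes close enough to a compact leaf $L$ passes through a common fixed point of the holonomy of $L$, and so cobounds a packet with $L$. Hence the torus leaves of a foliation of a closed 3-manifold lie in finitely many disjoint packets, unless all leaves are tori.

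\subsection{The homotopy class of a topological foliation}\label{class}
Our constructions produce topological foliations. By Calegari \cite{Ca} these are isotopic to $C^{\infty,0}$ foliations, but we need to follow the plane field through such isotopies.

Call a continuous map $\varphi\colon M\to M$ a \emph{push} if it is close to the identity and moves every point to the positive side of its plaque. The time-$\eps$ map of a transverse flow is a push; transverse flows exist for topological foliations \cite{HH}. A push determines a nowhere zero vector field $\exp^{-1}\varphi$. Any two sufficiently small pushes are homotopic through pushes, relative to the set where they agree: interpolate linearly in one foliation chart after another.

Thus $\F$ determines a homotopy class $[\F]$ of nowhere zero vector fields, invariant under isotopy. For a $C^{\infty,0}$ foliation it is the class of the positive normal field, so it is equivalent to the homotopy class of $T\F$. It can be read off from any transverse flow, and homotopies can be performed in any topological coordinates.

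\subsection{$I$-bundle replacement}
This operation blows up a leaf $L$ along a transverse flow, and inserts a foliated $I$-bundle over $L$. It preserves $[\F]$ and tautness \cite[\S2.5]{GY}. We call it \emph{trivial} if the inserted foliation is a product.

\begin{lem}[Gabai \cite{G92}; see {\cite[Lemma 2.3]{GY}}]\label{bundle}
Let $L$ be a connected orientable surface other than a disk, $a$ a boundary circle of $L$, and $\alpha\in\mathrm{Homeo}^+(I)$. There is a foliated $I$-bundle over $L$ with holonomy $\alpha$ along $a$. Its holonomy is trivial along the other boundary circles, except for at most one, independent of $\alpha$, where it is $\alpha^{\pm1}$.
\end{lem}

\subsection{General position}

\begin{lem}\label{gp}
Suppose $\F$ is taut and $S$ satisfies (1) of Theorem \ref{main}. After an isotopy of $S$ and $I$-bundle replacements, the following hold.
\begin{enumerate}[(a)]
\item Each component of $S$ either is a leaf, with the correct co-orientation unless it is a torus, or is transverse to $\F$ except at finitely many saddles, where the co-orientations agree.
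\item No component of $S$ is a torus foliated by circles.
\item No leaf of $\F|S$ has saddles at both ends.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Roussarie--Thurston general position together with Thurston's index formula; see \cite{R,Th,G00} and \cite[\S2.7]{GY}. Suppose a torus component is foliated by circles. Choose one circle whose leaf $L$ contains no saddle. The circle is essential in $L$, and $\pi_1(L)$ acts faithfully on the interval. An $I$-bundle replacement along $L$ therefore gives (b). Part (c) is then \cite[Lemma 4.2]{GY}.
\end{proof}

\section{Pinched foliations}

\begin{definition}
A \textbf{pinched foliation} $\E$ of $M$ consists of a finite union $C$ of disjoint homotopically essential circles, a foliation of $M-C$, and a flow on $M$ transverse to this foliation, with the following local model. Each \textbf{pinch circle} is $\{y=z=0\}$ in coordinates $(\theta,y,z)\in S^1\times[-1,1]^2$ whose $z$-lines are flow lines. There are continuous functions $h_-\le h_+$ of $y$, vanishing at $0$, which on each side of $0$ either coincide or are nowhere equal. On each of the sets $\{z\ge h_+(y)\}$ and $\{z\le h_-(y)\}$, the foliation extends across the pinch circle and is tangent to the graph.

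The two sets $\{h_-\le z\le h_+,\ \pm y>0\}$ are the \textbf{wedges}. The class $[\E]$ is the class of the flow.
\end{definition}

A wedge is a product $V\times(0,1]$, where $V$ is a circle or an annulus foliated as a suspension. The holonomies of the two wedges at a pinch circle need not be related. We call the leaves of $M-C$ \textbf{sheets}, and we complete them to surfaces with boundary by adding $V\times\{0\}$ to each wedge. No sheet with a boundary circle is a disk, since $C$ is essential. An $I$-bundle replacement along a sheet gives another pinched foliation, if the inserted intervals shrink to points at $C$.

\begin{lem}\label{open}
Let $\E$ be a pinched foliation. There are a foliation $\G$ with $[\G]=[\E]$ and a map $p\colon M\to M$ homotopic to the identity with the following properties. The set $p^{-1}(C)$ is a union of annuli foliated as suspensions. Each leaf of $\G|(M-p^{-1}(C))$ is mapped by $p$ onto the interior of a sheet as a covering. Any given finite set of closed leaves of $\E$ missing $C$ is left unchanged.
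\end{lem}

\begin{proof}
We remove one pinch circle $c$ at a time. Suppose that its two wedges have conjugate holonomies, acting on nondegenerate intervals. Then we can open $c$ along the flow into an annulus and glue the wedges by the conjugacy. So it is enough to make the holonomies conjugate by $I$-bundle replacements along sheets with nonempty boundary.

Let $a$ be the lowest leaf of the left wedge and $b$ the highest leaf of the right wedge, and let $L_a,L_b$ be their sheets. After trivial replacements, both wedges are nondegenerate and $L_a\ne L_b$. Now replace $L_a$ and $L_b$ by the bundles of Lemma \ref{bundle}, with holonomy $\alpha$ along $a$ and $\beta$ along $b$. Write $*$ for concatenation of homeomorphisms, from bottom to top. The holonomies of the wedges become
\[ \alpha*f(\alpha,\beta)\qquad\text{and}\qquad g(\alpha,\beta)*\beta . \]
Here $f$ and $g$ are obtained from fixed homeomorphisms of $I$ by replacing the identity, on at most two proper subintervals, with affinely rescaled copies of $\alpha^{\pm1}$ or $\beta^{\pm1}$. Boundary lines of $L_a$ and $L_b$ cause no further dependence on $\alpha$ and $\beta$, because a foliated bundle over a line is trivial.

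The metric $\sup|h-k|+\sup|h^{-1}-k^{-1}|$ on $\mathrm{Homeo}^+(I)$ is complete. For the maximum metric on pairs, the map $(\alpha,\beta)\mapsto(g(\alpha,\beta),f(\alpha,\beta))$ is a contraction. At its fixed point both holonomies are $\alpha*\beta$.

The map $p$ collapses all the inserted flow segments.
\end{proof}

\begin{cor}\label{chain}
In Lemma \ref{open}, $p$ maps each torus leaf of $\G$ either onto a torus sheet, or onto a cyclic chain of compact annular sheets which passes from one wedge to the opposite wedge at each pinch circle.
\end{cor}

\begin{proof}
A torus leaf meets $p^{-1}(C)$ in finitely many circles, which are essential in $M$. If there are any, they cut it into annuli, and each annulus covers a sheet.
\end{proof}

\section{Combinatorics of train tracks}

In this section $\Sigma$ is a compact connected surface with nonempty boundary, possibly nonorientable. We are given a circle bundle $\pi\colon K\to\Sigma$ with $K\subset M$, whose fibers are essential in $M$. It has an angle coordinate $\theta\in\R/\Z$, defined up to sign.

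A two-sided simple closed curve in $\Sigma$ is \textbf{null} if the torus over it separates $M$, that is, vanishes in $H_2(M;\Z/2)$. If all but one of the boundary curves of a subsurface are null, then so is the last.

\subsection{Diagrams}

\begin{definition}
A \textbf{diagram} is a co-oriented train track $\Gamma\subset\Sigma$ meeting $\partial\Sigma$ transversely in a finite set of \textbf{ends}, together with an orientation of the fibers, called the \textbf{sign}, over each complementary region. Circle components and switches of any valence are allowed. We impose no condition on the shapes of the regions.

A component of $\partial\Sigma-\Gamma$ is a \textbf{gap} if it is an arc, and a \textbf{free circle} otherwise. A gap is a \textbf{Reeb gap} if the co-orientations at its ends both point into it or both point out of it. The \textbf{boundary data} of $\Gamma$ are its co-oriented ends and the signs over the gaps and free circles.
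\end{definition}

A neighborhood of $\Gamma$ is fibered by ties. Let $\eta$ be the vector field along the ties given by the co-orientation, and over each region direct $\partial_\theta$ by the sign. Put
\[ X_\Gamma=a\,\eta+b\,\partial_\theta . \]
Here $a,b\ge0$ are functions on $\Sigma$ with $a+b>0$, the function $a$ is supported in the tie neighborhood, and $b$ vanishes near $\Gamma$. We regard $X_\Gamma$ as a section of the bundle of directions in $T\Sigma\oplus\R\partial_\theta$, which is an oriented $S^2$-bundle over $\Sigma$. For diagrams with the same boundary data we use the same values on $\partial\Sigma$.

\begin{definition}
A pinched foliation of $K$ is \textbf{adapted} to $\Gamma$ if the following hold.
\begin{enumerate}[(i)]
\item Its pinch circles are the fibers over the switches, and its sheets include the surfaces over the branches, with their co-orientations.
\item Over each region, with $\theta$ directed by the sign, the leaves are locally graphs $\theta=g(x,\lambda)$, where $\lambda\in\R$ is a positive transverse coordinate. The function $g$ is continuous, and each $g(x,\cdot)$ is an increasing homeomorphism commuting with unit translation.
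\item Near $\Gamma$, the function $g$ decreases strictly along the ties and tends to $\pm\infty$ at $\Gamma$.
\end{enumerate}
We use the same term for foliations of $\partial K$.
\end{definition}

An adapted foliation is transverse to the flow of $X_\Gamma$. Every leaf over a region spirals onto the surfaces over the sides of that region.

\begin{lem}\label{realize}
Suppose that each region of $\Gamma$ is a disk containing at most one gap, or an annulus meeting $\partial\Sigma$ in exactly one free circle. Then every foliation of $\partial K$ adapted to the boundary data extends to a pinched foliation adapted to $\Gamma$.
\end{lem}

\begin{proof}
On a region $R$ choose a continuous function $f$ satisfying (iii). If $R$ misses $\partial\Sigma$, take $g=f(x)+\lambda$.

Suppose $R$ contains a gap, over which $g_0$ is given. Let $q$ be the projection of a collar onto the gap, taking ties to ties. Interpolate between $g_0(q(x),\lambda)$ and $f(x)+\lambda$ by a cutoff function that is constant on ties. This works because (ii) and (iii) are convex conditions.

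Suppose $R$ contains a free circle. Choose $f$ to vanish on it, and choose a retraction $q$ onto it that is constant on ties near $\Gamma$. Take $g=f(x)+g_0(q(x),\lambda)$.

By (iii), the leaves near $\pi^{-1}(\Gamma)$ are graphs in the tie direction. So adding the sheets over $\Gamma$ gives a pinched foliation.
\end{proof}

\subsection{The homotopy class of a diagram}
Let $\hS$ be obtained from $\Sigma$ by capping each null free circle with a disk. For a region $R$, let $\widehat R$ be the corresponding region of $\hS$. If $R$ has $k$ cusps and $m$ gaps, of which $r$ are Reeb gaps, put
\[ \nu(R)=-\chi(\widehat R)+\tfrac12(k+m+r). \]
The quantity $\chi(\widehat R)-\frac12(k+m)$ is the usual additive index. Therefore
\begin{equation}\label{total}
 n:=\sum_R\nu(R)=-\chi(\hS)+\tfrac12\#\{\text{Reeb gaps}\}
\end{equation}
depends only on the boundary data. If $\Sigma$ is orientable, we orient all the fibers coherently, so that each region is positive or negative. We then write $\nu_\pm(\Gamma)$ for the sum of $\nu$ over the regions of sign $\pm$.

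Two sections of the $S^2$-bundle that agree on $\partial\Sigma$ have a difference class in $H^2(\Sigma,\partial\Sigma;\Z)$. It vanishes exactly when they are homotopic relative to $\partial\Sigma$. Such a homotopy is a homotopy of nowhere zero vector fields on $K$, relative to $\partial K$.

\begin{lem}\label{degree}
Let $\Gamma$ and $\Gamma'$ have the same boundary data.
\begin{enumerate}[(a)]
\item If $\Sigma$ is orientable, the difference class of $X_\Gamma$ and $X_{\Gamma'}$ in $\Z$ is $\pm(\nu_+(\Gamma)-\nu_+(\Gamma'))$.
\item If $\Sigma$ is nonorientable, the difference class lies in $\Z/2$. It changes when we reverse the sign of one region that is a disk with four cusps and no gaps.
\end{enumerate}
\end{lem}

\begin{proof}
Perturb both fields in the same way near $\partial\Sigma$, so that their $T\Sigma$-components point outward along the gaps and free circles. Then perturb these components to have isolated zeros in the regions. In the orientable case, the difference class is the difference of the algebraic numbers of points where the two fields point in the direction $+\partial_\theta$. These points are the zeros in positive regions.

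By the Poincar\'e--Hopf formula, the zeros in $R$ have total index $\chi(R)-k/2$, plus a term for each gap that depends only on the co-orientations at its ends. So the algebraic number for $\Gamma$ is $-\nu_+(\Gamma)$ plus a constant determined by the boundary data. This proves (a). In (b) the change is supported in a disk, where the same count gives $\pm1$.
\end{proof}

\subsection{A track containing a given 1-manifold}

\begin{prop}\label{track}
Fix boundary data. Let $s\subset\Sigma$ be a nonempty co-oriented properly embedded 1-manifold whose endpoints are among the given co-oriented ends, and which has no null circle component. There is a co-oriented train track $\Gamma\supset s$ with the given ends such that:
\begin{enumerate}[(a)]
\item Every region is as in Lemma \ref{realize}. Exactly $n$ regions are disks with four cusps and no gaps, and all others have $\nu=0$.
\item Cut $\Sigma$ along $s$, keeping both copies of $s$ in the track. Then every closed train path runs around a non-null simple closed curve.
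\end{enumerate}
\end{prop}

\begin{proof}
For each non-null free circle, add a parallel circle with either co-orientation. The collar between them will be a region, with $\nu=0$. Remove these collars and cut along the circles of $s$. Let $Q$ be one of the resulting pieces.

The \emph{terminals} of $Q$ are the given ends that lie in $Q$, together with one marked point on each boundary circle created by the cutting. Each end has a direction along $\partial Q$, its co-orientation. We may assign either direction to each marked point. An embedded arc with endpoints at terminals is \emph{admissible} if it has a co-orientation that agrees with the directions at both endpoints.

We can arrange that $Q$ contains an admissible arc. This is clear if $Q$ contains an arc of $s$. Otherwise $Q$ abuts a circle of $s$, and has a marked point there. It has a second terminal, since otherwise all its other boundary circles would be null, and that circle of $s$ would be null too. Join the two terminals by an arc and choose the direction at the marked point to suit.

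Take a maximal family of admissible arcs in $Q$ which have disjoint interiors, are pairwise non-isotopic, and include the arcs of $s$ in $Q$. Let $R$ be a complementary region. It has an arc of the family as a side. By maximality, every admissible arc in $R$ is parallel to such a side.

An orientation-reversing loop at a corner is admissible, so $R$ is orientable. Orient $R$, and direct admissible arcs so that the co-orientation is on the left. Each corner is then a source or a sink, and the admissible arcs in $R$ are those joining a source to a sink.

Suppose $R$ is not a disk. Let $u,v$ be the endpoints of a side belonging to the family. There are at least two classes of arcs from $u$ to $v$, and each is parallel to a side. So this boundary component of $R$ consists of two arcs of the family, and there are exactly two classes. Hence $R$ is an annulus. Its other boundary component has no corner, since such a corner could be joined to $u$ or $v$. That component is therefore a null free circle. We call $R$ a \emph{holed bigon}.

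Suppose $R$ is a disk. Every source is joined to every sink by a side belonging to the family, so there are at most two of each. Thus $R$ is one of the following:
\begin{itemize}
\item a half-disk, bounded by an arc and a Reeb gap;
\item a triangle, bounded by two arcs and a segment of $\partial Q$ joining corners of the same type;
\item a quadrilateral, bounded by four arcs.
\end{itemize}

To form $\Gamma$, let the arcs at each end merge into a single branch running to $\partial\Sigma$. Let the arcs at each marked point merge tangentially into the circle, all from the direction dictated by the co-orientations. A triangle becomes a disk with one cusp and one non-Reeb gap, or a disk with two cusps if its third side lies on a marked circle. So half-disks, triangles and holed bigons have $\nu=0$, and quadrilaterals have $\nu=1$. Now \eqref{total} gives (a).

For (b), a train path that traverses an arc of the family either leaves through $\partial\Sigma$ or enters a marked circle. In the latter case it can never leave the circle. So the closed train paths run around the circles of $s$ or the added circles, and none of these is null.
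\end{proof}

\section{The annular part of a foliation}

In this section and the next, $\F$ and $S$ satisfy conditions (1) and (2) of Theorem \ref{main} and the conclusions of Lemma \ref{gp}. Let $S^\circ$ be the union of the components of $S$ that are not leaves. All constructions below are made away from $S-S^\circ$.

\subsection{Bands and stacks}

\begin{lem}\label{bands}
There is a decomposition $S^\circ=B\cup P$ along disjoint closed transversals of $\F|S$ with the following properties.
\begin{enumerate}[(a)]
\item Each component of $B$, called a \textbf{band}, is an essential annulus or a torus, and contains no saddle.
\item The closed leaves of $\F|S$ lie in finitely many disjoint \textbf{stacks} in the interior of $B$. A stack is a closed leaf, or an annulus bounded by closed leaves and foliated as a suspension. The rest of $B$ is fibered by closed transversals.
\item Each component of $P$ has negative Euler characteristic. Every half-leaf of $\F|P$ ends on $\partial P$ or at a saddle.
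\end{enumerate}
\end{lem}

\begin{proof}
Closed leaves and closed transversals are essential in $S$, because all singularities are saddles. Remove the saddles and apply Theorem \ref{haef}. By Lemma \ref{gp}(c), the leaves that are closed subsets are exactly the circles. Their union $Z$ cannot accumulate at a saddle, for it would then accumulate on a separatrix. So $Z$ is compact. Nearby circles cobound suspension annuli, and together with Lemma \ref{gp}(b) this gives the stacks.

Let each torus component of $S^\circ$ be a band. In the other components, the closed leaves in one isotopy class lie between two outermost ones, which may coincide, and there is no saddle between these. Enlarge this set slightly to a band with transverse boundary. The last assertion of (b) follows from the Poincar\'e--Bendixson theorem, applied to a torus without closed leaves after cutting along a closed transversal. The components of the complement $P$ have negative Euler characteristic.

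Suppose a half-leaf $\ell$ in $P$ does not end. Its limit set contains a half-leaf that neither closes up nor ends. The latter crosses some short transversal twice, and so meets a simple closed transversal $\delta$. Then $\ell$ crosses $\delta$ infinitely often in the same direction, so $\delta$ does not separate its component of $P$. Transfer a thin neighborhood of $\delta$ to $B$. This lowers the genus of $P$, so it can happen only finitely often.
\end{proof}

\begin{lem}\label{measure}
There is a product neighborhood $P\times[-\eps,\eps]$, with second coordinate $t$ increasing toward the positive side of $S$, on which $\F$ is given by $t+u=\mathrm{const}$. Here $u$ is a continuous local first integral of $\F|P$, well defined up to additive constants.
\end{lem}

\begin{proof}
Orient $\F|P$. Every leaf other than a separatrix runs from the incoming boundary to the outgoing boundary, and the incoming separatrices begin at distinct points. Choose a nonatomic measure of full support on the incoming boundary. Near the starting points of the two separatrices entering a saddle, let it be the pullback of the transverse coordinate of a foliation chart at that saddle.

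Transporting along leaves gives an invariant transverse measure for $\F|P$, and hence $u$. By the choice made at the saddles, the measure extends to $\F$ on a neighborhood of $P$. All tangencies are positive, so there is a flow positively transverse to both $\F$ and $P$ \cite[Proposition 7.2]{GY}. Let $t$ be the signed measure along its flow lines.
\end{proof}

Choose increasing homeomorphisms $\psi_+\colon(0,\eps]\to(-\infty,\eps]$ and $\psi_-\colon[-\eps,0)\to[-\eps,\infty)$ equal to the identity near $\pm\eps$. To \textbf{spin along $P$} is to replace $\F$ on $P\times[-\eps,\eps]$ by the foliation consisting of $P$ and the surfaces $\psi_\pm(t)+u=\mathrm{const}$. It is again transverse to the $t$-lines. Every leaf other than the components of $P$ reaches $\partial P\times[-\eps,\eps]$, and there it spirals onto $\partial P$.

\subsection{Annulus leaves}
Let $N$ be $M$ cut along $S^\circ$. Each stack has two copies in $\partial N$.

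\begin{lem}\label{annuli}
The compact annulus leaves of $\F|N$ lie in finitely many disjoint packets, whose ends lie in the copies of the stacks. The remaining closed leaves in $\partial N$ lie in finitely many disjoint \textbf{wild blocks}. A wild block is a closed leaf or a subannulus of a stack bounded by closed leaves, and it is disjoint from the packets.
\end{lem}

\begin{proof}
Let $Z'$ be the union of the closed leaves in $\partial N$ that bound annulus leaves. It is open in the set of closed leaves, since a fixed point of the holonomy of an annulus gives a parallel annulus.

It is also closed. Double $N$, remove the saddle points, and apply Theorem \ref{haef}. The doubled annuli avoid a neighborhood of the saddles, since the closed leaves of $\F|S$ do. So a limit of doubled annuli is a compact leaf, parallel to the nearby ones.

Call two annulus leaves equivalent if they coincide or cobound a packet with ends in the stacks. The classes are open, so there are finitely many, and each is compact. No stack is a torus, so each class lies in the packet between its two extreme members. Finally, remove the ends of these packets from the stacks. Trim each remaining component that contains closed leaves to its outermost closed leaves. These are the wild blocks.
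\end{proof}

\subsection{The circle bundle}
Give each wild block a short product collar in $N$. Choose a transverse flow that contains the $t$-lines of Lemma \ref{measure}, and the $I$-fibers of the stacks, the packets and these collars. Collapse all these $I$-fibers to points. We are only shrinking segments of flow lines, so the quotient may be identified with $M$, keeping the flow lines and the isotopy class of $S$.

Each stack becomes a circle and each packet becomes an annulus. Each collar becomes an annulus that we call a \textbf{stub}. The image of $\F$ is a pinched foliation $\overline\F$ with $[\overline\F]=[\F]$. Its pinch circles are the collapsed stacks and the far ends of the stubs. At the far end of a stub, one wedge is the stub itself. The other wedge leads into the leaves of $\F|N$ that meet the wild block.

Let $K$ be a regular neighborhood of the union of the bands, the annuli and the stubs, truncated at $\partial B$ and just before the far ends of the stubs. Choose it so that
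\[ S\cap K=B,\qquad K\cap(P\times[-\eps,\eps])=\partial P\times[-\eps,\eps]. \]
It is a circle bundle $\pi\colon K\to\Sigma$, where $\Sigma$ may be disconnected. The fibers are homotopic to essential curves in $S$, so they are essential in $M$. The bands lie over a co-oriented 1-manifold $s$. It meets every component of $\Sigma$, and by condition (2) it has no null circle. The annuli and stubs lie over a co-oriented train track $\tau$. This track meets $s$ transversely, exactly at its switches.

\begin{lem}\label{adapted}
The fibration and the coordinate $\theta$ can be chosen so that $\overline\F|K$ is adapted to $\tau$, for some signs. Near $\pi^{-1}(\tau)$ the flow lines are the ties, and near $\partial P$ the $t$-lines are transverse to the fibers with $\theta$ constant along them.
\end{lem}

\begin{proof}
Choose $\theta$ on the bands, annuli and stubs, and extend it to be constant on the flow lines in question. On each side of a collapsed packet or wild block, the adjacent part of $\partial N$ has no closed leaves. So the holonomy on that side of the annulus or stub has no fixed point, and is conjugate to a translation. A cross-section of a one-sided neighborhood therefore has a coordinate $x>0$ in which the leaves are $\theta=\pm\log x+\mathrm{const}$. The same applies on both sides of each cusp.

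The choices at the two ends of a branch can be interpolated. Indeed, in the coordinates given by $\theta$ and the leaf parameter, the suitable fibrations by circles are monotone families of graphs of increasing functions, and these form a convex set. Over the rest of each band, use the closed transversals of Lemma \ref{bands}(b) and a product neighborhood. The sign of a region is the direction in which the fibers are positively transverse.
\end{proof}

At each switch, bend $\tau$ to be tangent to $s$, with matching co-orientation. Let $\Gamma_0$ be the resulting diagram $\tau\cup s$, with the signs inherited from $\tau$. Tilt $X_\tau$ toward $\partial_t$ near the endpoints of $s$, so that it agrees with $X_{\Gamma_0}$ on $\partial K$. It remains transverse to $\overline\F$. The fields $X_\tau$ and $X_{\Gamma_0}$ are nowhere opposite, if the bending is done where $X_\tau$ is tangent to the ties. So
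\begin{equation}\label{tilt}
 X_\tau\simeq X_{\Gamma_0}\quad\text{relative to }\partial K .
\end{equation}

\subsection{The inequality}
From now on we consider one component of $\Sigma$ at a time. We form $\hS$ using the boundary data of $\Gamma_0$, and we use this $\hS$ also for the regions of $\tau$.

\begin{lem}\label{ineq}
If $\tau\neq\emptyset$, every region $R$ of $\tau$ satisfies
\[ 0\le\nu(R)\le\sum\nu(R'), \]
where the sum is over the regions $R'$ of $\Gamma_0$ into which $s$ cuts $R$. Whether or not $\tau$ is empty, if $\Sigma$ is orientable then $0\le\nu_+(\Gamma_0)\le n$.
\end{lem}

\begin{proof}
Along $\partial R$, the co-orientation changes between inward and outward at each cusp and each non-Reeb gap, and nowhere else. So there is an even number of these. Hence $\nu(R)<0$ only if $\widehat R$ is a disk whose boundary is a smooth closed path in $\tau$.

Suppose this happens. The path runs only along packets, since stubs lead to $\partial\Sigma$. At each switch it follows the outermost branch on both sides. The end leaves of these two packets that face $R$ meet along an extreme closed leaf of the stack. So the end leaves facing $R$ fit together to form a torus leaf of $\F$. It is homologous to the torus over $\partial\widehat R$, and this curve is null because $R$ is a disk with null holes. Thus $\F$ has a separating leaf, contradicting tautness.

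Cutting along an arc of $s$ raises the Euler characteristic by $1$. Each endpoint of the arc adds at least $1/2$ to $\nu$. An endpoint on $\tau$ creates a cusp. An endpoint on $\partial\Sigma$ increases the number of gaps by one, and does not decrease the number of Reeb gaps. This proves the second inequality, and it follows that $\nu_\pm(\Gamma_0)\ge0$.

If $\tau=\emptyset$, then $\Sigma$ is a disk or an annulus, and the two regions of $\Gamma_0=s$ have $\nu=0$.
\end{proof}

Individual regions of $\Gamma_0$ may have $\nu=-1$; this is how the bad solid tori of \cite{GY} appear. Lemma \ref{ineq} says that they are offset by regions of the same sign.

\section{Construction of the new foliation}

\subsection{Choosing the signs}
Apply Proposition \ref{track} to $s$ and the boundary data of $\Gamma_0$, obtaining a track $\Gamma$. A region that meets $\partial\Sigma$ contains just one gap or free circle, and takes its sign from there. The signs of the other regions, including the $n$ quadrilaterals, are free.

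\begin{prop}\label{signs}
The signs can be chosen so that $X_\Gamma\simeq X_{\Gamma_0}$ relative to $\partial K$.
\end{prop}

\begin{proof}
If $\Sigma$ is orientable, make exactly $\nu_+(\Gamma_0)$ of the quadrilaterals positive. This is possible by Lemma \ref{ineq}, and Lemma \ref{degree}(a) applies. If $\Sigma$ is nonorientable and $n>0$, apply Lemma \ref{degree}(b).

Suppose then that $\Sigma$ is nonorientable and $n=0$. We show that any choice of signs works. By \eqref{total}, $\hS$ is a M\"obius band or a Klein bottle, and there are no Reeb gaps. Since regions are orientable, $\tau\ne\emptyset$. By Lemma \ref{ineq} and Proposition \ref{track}, all regions of $\tau$ and of $\Gamma$ have $\nu=0$. In $\hS$, each of them is either a strip whose two ends are cusps or non-Reeb gaps, or an annulus without cusps or gaps.

So the co-orientations of $\tau$ and $\Gamma$ extend across the regions to nowhere zero vector fields $v$ and $v'$ on $\hS$, which are tangent to the boundary and agree there. Extend $X_\tau$ and $X_\Gamma$ over the capping disks as $\pm\partial_\theta$. They are nowhere opposite to $v$ and $v'$ respectively. By \eqref{tilt}, it suffices to show that $v$ and $v'$ have difference class zero in $H^2(\hS,\partial\hS)\cong H^2(\Sigma,\partial\Sigma)$.

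We first find a nonseparating curve or arc transverse to $v$. In each stack, before collapsing, choose an $I$-fiber $J$, and let $Z_J$ be its intersection with the closed leaves. The holonomy of each packet is a homeomorphism between subintervals of these fibers, and it matches up the sets $Z_J$. Suspend these homeomorphisms along the branches of $\tau$, and use product foliations along the stubs. Fill the strips with product foliations, and the annuli with product or Reeb foliations. This gives a co-oriented foliation $\HH$ of $\hS$, which we may take to be transverse to $v$.

The leaves of $\HH$ carry each component of $J-Z_J$ onto another such component, or out to the boundary. So every closed leaf of $\HH$ is parallel to one that passes through some $Z_J$. The torus over the latter is homologous to a torus leaf of $\F$. Since $\F$ is taut, no closed leaf of $\HH$ is null, and so none separates $\hS$.

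If $\hS$ is a Klein bottle, then $\HH$ has a closed leaf $\gamma$ by Kneser's theorem \cite{K}. It is two-sided and nonseparating. If $\hS$ is a M\"obius band, every two-sided circle separates, so $\HH$ has no closed leaf. In particular $\tau$ has no annular region, and $\HH$ is transverse to the boundary. By the Poincar\'e--Bendixson theorem some leaf $\gamma$ is an arc. Its two ends are co-oriented in the same direction along $\partial\hS$, so it is nonseparating.

Each component of $s$ is nonseparating for the same reasons, and is transverse to $v'$. A two-sided nonseparating circle in the Klein bottle is unique up to isotopy, as is a nonseparating arc in the M\"obius band. So both $v$ and $v'$ have winding number zero along $\gamma$, relative to its normal. We may therefore homotope them, through nowhere zero tangent fields and relative to the boundary, to agree along $\gamma$. The surface $\hS$ cut along $\gamma$ is orientable. Over it both fields miss the section $\partial_\theta$, so they are homotopic relative to its boundary.
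\end{proof}

\subsection{The foliation}

\begin{prop}\label{nosep}
There is a foliation $\G$ with $[\G]=[\F]$ and no separating torus leaf, such that every component of $S$ is a leaf. The co-orientations agree, except possibly on torus components.
\end{prop}

\begin{proof}
Outside $K$, take $\overline\F$ and spin it along $P$. The resulting foliation of $\partial K$ is adapted to the boundary data of $\Gamma_0$. Extend it over $K$ by Lemma \ref{realize}, using the diagram $\Gamma$ of Proposition \ref{signs} in each component. Call this pinched foliation $\E$.

Outside $K$, both $\E$ and $\overline\F$ are transverse to a common flow, which follows the $t$-lines on $P\times[-\eps,\eps]$. Inside $K$ they are transverse to $X_\Gamma$ and $X_\tau$. By \eqref{tilt} and Proposition \ref{signs}, $[\E]=[\overline\F]=[\F]$.

Since $s\subset\Gamma$, the surface $S$ is a union of sheets and pinch circles of $\E$. Split $M$ along $S$ and insert $S\times[-1,1]$ with the product foliation. The result is a pinched foliation in the same class, in which $S=S\times\{0\}$ misses the pinch circles. Let $\G$ and $p$ be given by Lemma \ref{open}, leaving $S$ unchanged.

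Let $T$ be a torus leaf of $\G$. By Corollary \ref{chain}, $p(T)$ is a torus sheet or a cyclic chain of compact annular sheets. A sheet that meets $K$ over a region of $\Gamma$, or meets $P\times[-\eps,\eps]$ away from the copies of $P$, spirals onto another sheet. It is noncompact, and so does not occur in $p(T)$.

Suppose that $p(T)$ meets $K$. It follows a train path of $\Gamma$ split along $s$, or a parallel copy of $s$. This path cannot reach an endpoint of $s$. For beyond that point the sheet contains a copy of a component of $P$, whose fundamental group is nonabelian and injects into $\pi_1(M)$.

Nor can the path reach an end of $\tau$. For then the chain would cross the far end of a stub, into a compact sheet that avoids the spiralling parts just described. That sheet is a leaf of $\F|N$ meeting a wild block, with a collar removed, so it is not an annulus.

The path is therefore closed. By Proposition \ref{track}(b), it runs around a non-null curve. Thus $T$ is homologous to a nonzero multiple of a nonseparating torus, and does not separate.

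If $p(T)$ misses $K$, it is a torus leaf of $\F$ or a parallel copy of one. It does not separate, because $\F$ is taut.
\end{proof}

\section{Restoring tautness}

\begin{lem}\label{reverse}
Let $\Pi$ be a packet of tori in a foliation $\G$, and suppose no other torus leaf meets a neighborhood of $\Pi$. Then $\G$ can be changed near $\Pi$ so that the co-orientation of $\Pi$ is reversed, while $[\G]$ and the set of torus leaves stay the same.
\end{lem}

\begin{proof}
The holonomy on one outer side of $\Pi$ is generated by commuting germs $f,g$ at $0$, which have no common fixed point in $(0,\delta]$. Suppose $f$ fixes a small $x>0$. The decreasing sequence of iterates of $x$ under $g$ or $g^{-1}$ converges to a common fixed point, which must be $0$. So $g$ has no fixed point in $(0,x]$. In any case, then, one generator has no fixed point near $0$. It is conjugate to a unit translation, and the other generator becomes the germ of a lift $h$ of a circle homeomorphism.

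Holonomy determines the germ of a foliation along a compact leaf. So a collar on this side has coordinates $(\theta,y,x)\in T^2\times[0,\delta]$ in which the leaves are $\{x=0\}$ and
\[ \theta=\pm\log x+(1-y)\lambda+y\,h(\lambda),\qquad 0\le y\le1 . \]
Replace $\pm\log x$ by a smooth function that agrees with it near $x=\delta$ and equals $\mp\log x$ near $x=0$. Keep the co-orientation of the fibers $\partial_\theta$ for $x>0$. This reverses the co-orientation induced on $\{x=0\}$. Do the same on the other side of $\Pi$, and reverse the co-orientation of the leaves in $\Pi$. All leaves in the two collars still spiral onto $\Pi$, so no torus leaves are created.

The union of $\Pi$ and the collars is a product $T^2\times I$. On it, the old and new foliations are transverse to vector fields that depend only on the $I$-coordinate. These are tangent to $I$ near $\Pi$, and equal to the respective fields $\pm\partial_\theta$ toward the two ends. They define two paths in $S^2$ with the same endpoints, and so are homotopic relative to the boundary.
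\end{proof}

A \emph{mixed multigraph} has both directed and undirected edges. It is \emph{strongly connected} if every vertex can be reached from every other, with undirected edges usable in both directions.

\begin{thm}[Boesch--Tindell \cite{BT}]\label{robbins}
If a finite mixed multigraph is strongly connected and no edge is a bridge of the underlying graph, then the undirected edges can be directed so that it remains strongly connected.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $S$ is a union of leaves of a taut foliation $\G$ with $[\G]=[\F]$. Then (1) holds. A positive closed transversal through one component of $S$ has positive intersection with any union of components containing that one. So (2) holds.

Conversely, assume (1) and (2), and let $\G$ be given by Proposition \ref{nosep}. If all its leaves are tori, replace one of them, not in $S$, by an $I$-bundle whose interior leaves are noncompact. The torus leaves now lie in finitely many disjoint packets.

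Form the graph whose vertices are the complementary components of the packets and whose edges are the packets. It has no bridge, since no torus leaf separates. If a packet contains components of $S$, then by (2) they are all co-oriented in the same direction. Direct the corresponding edge in that direction, and leave the other edges undirected.

This mixed multigraph is strongly connected. Otherwise there is a proper nonempty set of vertices such that every edge joining it to its complement is directed into it. Choosing one component of $S$ from each of these packets gives a null-homologous union, contrary to (2).

Direct the remaining edges by Theorem \ref{robbins}. Use Lemma \ref{reverse} to give every packet the co-orientation of its edge. Now $S$ is a union of leaves with the correct co-orientation, and the class is still $[\F]$. Every edge lies on a directed cycle. So every torus leaf is met by a loop that crosses torus leaves only in the positive direction. Hence there is no dead end.

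Finally, isotope the foliation to be $C^{\infty,0}$ \cite{Ca}, and move the leaves isotopic to $S$ back to $S$ by a smooth isotopy. The absence of dead ends is a topological property, so the foliation is taut. By \S\ref{class}, its plane field is homotopic to $T\F$.
\end{proof}

\section{Toral boundary and a remaining conjecture}

The proof extends to manifolds with boundary, provided that the foliation and the surface are co-oriented compatibly there.

\begin{thm}
Let $M$ be a compact 3-manifold whose boundary consists of tori fibered by oriented circles. Let $\F$ be a taut foliation, and let $S$ be a properly embedded incompressible surface without disk components. Suppose that the circles are positively transverse to both $\F$ and $S$, and that:
\begin{enumerate}
\item each component of $S$ either is a leaf, or has boundary transverse to $\F$ and is transverse to $\F$ except at finitely many positive saddles;
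\item no nonempty union of components of $S$ vanishes in $H_2(M,\partial M)$.
\end{enumerate}
Then $S$ is isotopic to a union of leaves of a taut foliation $\G$, positively transverse to the same circles. Moreover, positive transverse vector fields for $\F$ and $\G$ that follow the circles on $\partial M$ are homotopic relative to $\partial M$.
\end{thm}

\begin{proof}
Use homology relative to $\partial M$, and let all transverse flows follow the given circles on $\partial M$. This is possible on $P\times[-\eps,\eps]$, because the circles are positively transverse to $S$. Spinning and $I$-bundle replacement preserve such flows. All the other modifications take place in the interior of $M$. The remaining changes are as follows.

In Lemma \ref{bands}, the closed leaves miss $\partial S$, and $\partial P$ includes $\partial S^\circ$. Components of $P$ that meet $\partial M$ may now be annuli. Lemma \ref{measure} uses only that $\partial P$ is transverse and that half-leaves end, so it is unaffected.

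In Lemma \ref{annuli}, consider only annulus leaves disjoint from $\partial M$, and double along $\partial M$ before applying Theorem \ref{haef}. Then $K$ lies in the interior of $M$.

In Proposition \ref{nosep}, the new annular sheets that arise from these two changes meet $\partial M$. They therefore cannot occur in the image of a torus leaf.

Finally, every leaf that meets $\partial M$ meets one of the circles, which is a closed transversal. So the frontier of a dead end consists of closed leaves. They are tori by the Poincar\'e--Hopf formula \cite[\S2.9]{GY}, and Section 7 applies as written.
\end{proof}

One question from \cite{GY} is not settled here. Gabai and Yazdi conjecture that their theorem fails if both foliations are required to be $C^2$ \cite[Conjecture 8.1]{GY}. Our construction uses $I$-bundle replacement in an essential way, in Lemma \ref{open}. It yields only a $C^{\infty,0}$ foliation even when $\F$ is smooth, so it neither proves nor disproves that conjecture.

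\begin{thebibliography}{99}

\bibitem{BT} F. Boesch and R. Tindell, \emph{Robbins's theorem for mixed multigraphs}, Amer. Math. Monthly 87 (1980), 716--719.

\bibitem{CG} S. Caillat-Gibert, \emph{Compact leaves in Reebless or taut foliations}, arXiv:1105.3103.

\bibitem{Ca} D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001), 579--585.

\bibitem{Ci} A. V. Cigna, \emph{Sutured manifold hierarchies and the Thurston norm}, arXiv:2604.19611.

\bibitem{G83} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983), 445--503.

\bibitem{G92} D. Gabai, \emph{Taut foliations of 3-manifolds and suspensions of $S^1$}, Ann. Inst. Fourier 42 (1992), 193--208.

\bibitem{G00} D. Gabai, \emph{Combinatorial volume preserving flows and taut foliations}, Comment. Math. Helv. 75 (2000), 109--124.

\bibitem{GY} D. Gabai and M. Yazdi, \emph{The fully marked surface theorem}, Acta Math. 225 (2020), 369--413. Numbering as in arXiv:2008.07223.

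\bibitem{Go} S. Goodman, \emph{Closed leaves in foliated 3-manifolds}, Comment. Math. Helv. 50 (1975), 383--388.

\bibitem{H} A. Haefliger, \emph{Vari\'et\'es feuillet\'ees}, Ann. Scuola Norm. Sup. Pisa 16 (1962), 367--397.

\bibitem{HH} G. Hector and U. Hirsch, \emph{Introduction to the geometry of foliations, Part B}, Vieweg, 1983.

\bibitem{K} H. Kneser, \emph{Regul\"are Kurvenscharen auf den Ringfl\"achen}, Math. Ann. 91 (1924), 135--154.

\bibitem{N} S. P. Novikov, \emph{Topology of foliations}, Trans. Moscow Math. Soc. 14 (1965), 268--304.

\bibitem{R} R. Roussarie, \emph{Plongements dans les vari\'et\'es feuillet\'ees et classification de feuilletages sans holonomie}, Publ. Math. IH\'ES 43 (1974), 101--141.

\bibitem{Th} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\bibitem{X} Y. Xie, \emph{The Euler classes of taut foliations on graph manifolds}, arXiv:2609.39875.

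\bibitem{Y1} M. Yazdi, \emph{On Thurston's Euler class-one conjecture}, Acta Math. 225 (2020), 313--368.

\bibitem{Y2} M. Yazdi, \emph{Thurston norm and the Euler class}, arXiv:2604.08096.

\end{thebibliography}

\end{document}
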